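\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs,esint,enumitem}
\usepackage[left=3.25cm,right=3.25cm,top=3cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{label={\rm (\alph{*})}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\lebe}{\mathrm L}
\newcommand{\sobo}{\mathrm W}
\newcommand{\hold}{\mathrm C}
\newcommand{\ball}{\mathrm B}
\newcommand{\locc}{\mathrm{loc}}
\newcommand{\gap}{\mathscr D}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

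\title{Convex variational problems without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the range of $p>1$ in which all vector-valued minimizers of convex
autonomous integrals with $p$-growth on $\R^n$ are continuous. Without any ellipticity,
differentiability or structure assumption on the integrand, gradients of minimizers are
integrable beyond the exponent $\frac{np}{n-1}$, so that minimizers are H\"older
continuous for $p\geq n-1$. Both exponents are sharp: for every $1<p<n-1$, the $p$-th
power of a suitable strictly convex $\hold^1$-norm has an unbounded minimizer.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Convexity and growth of the integrand are all that the direct method needs in order to
produce a minimizer. Regularity theory usually asks for much more, namely two-sided
bounds on the second derivatives of the integrand. For scalar problems these bounds are
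irrelevant to continuity, which follows from growth alone \cite{GG82}. For vectorial
problems, minimizers can be singular, and even unbounded, although the integrand is
smooth and uniformly convex \cite{Necas77,SY02,MS16}. What remains are the results in
low dimensions: by Morrey \cite{Morrey38}, minimizers of such integrands are smooth in
the plane, and by Campanato \cite{Campanato83}, minimizers of elliptic problems with
growth $p\geq2$ are H\"older continuous if $p\geq n-2$.

Both theorems are proved by differentiating the Euler--Lagrange system, and so they do
not apply to a general convex integrand, which may have flat parts and kinks at all
scales. Powers of the operator norm are of this kind, and ellipticity is often lost or
unknown after relaxation or homogenization. To our knowledge, it has remained open
whether minimizers are continuous in this generality, even for $n=2$ and $p<2$, or for
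$n=3$ and $p=2$. We settle this question for all $n\geq 2$ and $p>1$. The threshold
turns out to be $p=n-1$, halfway between those of Sobolev's embedding and of Campanato's
theorem.

\subsection{Setting and known results}\label{sec:setting}
Let $n\geq2$, $N\geq1$ and $1<p<\infty$, and let $\Omega\subset\R^n$ be open. We consider
\emph{convex} integrands $F\colon\R^{N\times n}\to\R$ with
\begin{equation}\label{eq:growth}
\gamma|z|^p-\Gamma\mu^p\leq F(z)\leq\Gamma(\mu^p+|z|^p)
\qquad\text{for all }z\in\R^{N\times n},
\end{equation}
where $0<\gamma\leq\Gamma<\infty$ and $0\leq\mu\leq1$. A map
$u\in\sobo^{1,p}_{\locc}(\Omega;\R^N)$ is a \emph{local minimizer} for $F$ if
\begin{equation}\label{eq:min}
\int_{U}F(\nabla u)\dif x\leq\int_{U}F(\nabla u+\nabla\varphi)\dif x
\qquad\text{for all }\varphi\in\sobo_0^{1,p}(U;\R^N)
\end{equation}
and all open $U\Subset\Omega$.

The general result available in this setting is that of Giaquinta \& Giusti
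\cite{GG82}. It gives $\nabla u\in\lebe_{\locc}^{p+\varepsilon}$, with a gain
$\varepsilon>0$ that deteriorates as $\Gamma/\gamma\to\infty$, and so it yields
continuity for the entire class only if $p\geq n$. Stronger conclusions have been
obtained under additional hypotheses. Non-differentiable convex perturbations of the
$p$-energy are treated in \cite{FF97} for $N=1$, and in \cite{CP03} for radial
integrands. Other structure conditions make De Giorgi's method applicable to each
component \cite{CFLM20}. The duality approach of \cite{CKP14,DKK24} allows for
non-standard growth, but assumes strong convexity. Finally, it suffices to have
ellipticity at infinity; see \cite{CE86,DK05,SS10,Strong26a}.

\subsection{Main results, context and ideas of proof}
Our first theorem shows that convexity by itself produces a gain of integrability which
is bounded below independently of the integrand.

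\begin{theorem}[Higher integrability and continuity]\label{thm:main}
Let $F$ be convex with \eqref{eq:growth}. There exist an exponent $q>\frac{np}{n-1}$ and
a constant $c$, both depending only on $n,N,p,\gamma,\Gamma$, such that every local
minimizer $u$ satisfies
\begin{equation}\label{eq:main}
\Big(\fint_{\ball_R(x_0)}|\nabla u|^q\dif x\Big)^{\frac1q}
\leq c\,\Big(\fint_{\ball_{2R}(x_0)}(\mu^p+|\nabla u|^p)\dif x\Big)^{\frac1p}
\qquad\text{whenever }\ball_{2R}(x_0)\Subset\Omega.
\end{equation}
In particular, if $p\geq n-1$, then $u\in\hold_{\locc}^{0,\alpha}(\Omega;\R^N)$ with
$\alpha=1-\frac nq>1-\frac{n-1}p$.
\end{theorem}

Thus planar minimizers are continuous for every $p>1$, and for quadratic growth
minimizers are continuous if $n\leq3$. The second theorem shows that none of these
exponents can be improved, even for strictly convex $\hold^1$-integrands.

\begin{theorem}[Singular minimizers]\label{thm:example}
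Let $n\geq2$, $1<p<\infty$, $0<\beta<1$ and $0<a<n-1-\beta$. There exist
$N\in\mathbb N$, a strictly convex norm $\|\cdot\|$ on $\R^{N\times n}$ which is locally
$\hold^{1,\beta}$ away from zero, and a local minimizer
$u\in\sobo^{1,p}_{\locc}(\R^n;\R^N)$ for $F=\frac1p\|\cdot\|^p$, such that $u$ is
positively homogeneous of degree $1-\frac ap$ and
\[
\|\nabla u(x)\|=|x|^{-\frac ap}\qquad\text{for all }x\neq0.
\]
For suitable $a$ and $\beta$, one therefore obtains minimizers which
\begin{enumerate}
\item are not locally bounded, if $p<n-1$;
\item do not belong to $\sobo^{1,q}_{\locc}$, for any given $q>\frac{np}{n-1}$;
\item do not belong to $\hold^{0,\alpha}_{\locc}$, for any given
$\alpha>1-\frac{n-1}p$, if $p\geq n-1$.
\end{enumerate}
\end{theorem}

Together, the two theorems say that \emph{all local minimizers for all convex integrands
with $p$-growth are continuous if and only if $p\geq n-1$}. The way in which $\beta$
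enters Theorem~\ref{thm:example} is optimal as well. By homogeneity, its integrands
satisfy \eqref{eq:growth} and
\begin{equation}\label{eq:beta}
|\nabla F(z)-\nabla F(z')|\leq\Lambda(\mu+|z|+|z'|)^{p-1-\beta}|z-z'|^\beta
\qquad\text{for all }z\neq z'
\end{equation}
with $\mu=0$ and some $\Lambda>0$, and we have the following counterpart.

\begin{theorem}[Integrands with H\"older continuous gradient]\label{thm:beta}
Let $F\in\hold^1(\R^{N\times n})$ be convex and satisfy \eqref{eq:growth} and
\eqref{eq:beta} with $0<\beta\leq1$. Then every local minimizer belongs to
$\sobo^{1,q}_{\locc}(\Omega;\R^N)$ for all $1\leq q<\infty$ with $(n-1-\beta)q<np$. In
particular, it is locally H\"older continuous if $p>n-1-\beta$.
\end{theorem}

Theorem~\ref{thm:main} also supplies comparison maps for non-autonomous and non-convex
problems. The next statement covers convex integrands with continuous coefficients, and
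integrands that are asymptotic to an arbitrary convex one.

\begin{corollary}[Perturbations]\label{cor:pert}
Let $p\geq n-1$, fix $\gamma,\Gamma$, and let
$f\colon\Omega\times\R^N\times\R^{N\times n}\to\R$ be a Carath\'eodory function. Suppose
that for all $x_0\in\Omega$ and $\varepsilon>0$ there are a neighbourhood $U$ of $x_0$,
a constant $C_\varepsilon$ and a convex $F$ satisfying \eqref{eq:growth} with $\mu=1$,
such that
\[
|f(x,y,z)-F(z)|\leq\varepsilon|z|^p+C_\varepsilon
\qquad\text{on }U\times\R^N\times\R^{N\times n}.
\]
Then every local minimizer of $\int f(x,u,\nabla u)\dif x$ belongs to
$\hold^{0,\alpha}_{\locc}(\Omega;\R^N)$ for all $0<\alpha<1-\frac nq$, with $q$ as in
Theorem~\ref{thm:main}.
\end{corollary}

Let us describe the proofs. Every minimizer has a divergence-free \emph{stress}
$\sigma\in\partial F(\nabla u)$, and convexity gives
\begin{equation}\label{eq:gap}
\gap(x,y)\coloneqq\langle\sigma(x)-\sigma(y),\nabla u(x)-\nabla u(y)\rangle\geq0.
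\end{equation}
For uniformly elliptic problems, $\gap(x,x+h)$ dominates
$|\nabla u(x+h)-\nabla u(x)|^2$ and has local integrals of order $|h|^2$. Neither fact
is available here.

\smallskip
(a) \textbf{Large jumps of the energy density.} The quantity $\gap$ need not detect
oscillations of $\nabla u$. It does, however, detect changes of $\mu^p+|\nabla u|^p$ by
more than a fixed factor. In Section~\ref{sec:sobolev} we show that a fractional Sobolev
inequality remains true if only such changes are counted.

\smallskip
(b) \textbf{Testing with the half-Laplacian.} Finite differences give
$\int\gap(x,x+h)\dif x\leq c|h|$. This misses the borderline case $p=n-1$, and with it
$n=3$, $p=2$. We instead integrate the finite difference identity against $|h|^{-n-1}$
\emph{before} taking absolute values. The cut-off error then becomes a Riesz transform
of $\nabla u$, and one obtains a reverse H\"older inequality at the critical exponent.

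\smallskip
(c) \textbf{Rough homogeneous minimizers.} As in \cite{Necas77,SY02,MS16}, we first
construct a homogeneous map and its stress, and then fit an integrand to them. For
$a>n-2$ the pair cannot be smooth away from the origin. Indeed, we would then have
$\int_{\ball_R}\gap(x,x+h)\dif x\leq c|h|^2R^{n-2-a}\to0$ as $R\to\infty$, which is
incompatible with (a). We therefore prescribe the pairing
$\langle\nabla u(x),\sigma(y)\rangle$ on the sphere by an explicit kernel with a
singularity of order $s\in(1,2)$ on the diagonal. This singularity has the sign required
by convexity precisely when $s<n-a$, which is the origin of the number $n-1$. The kernel
has infinite rank. We reduce it to finitely many components by letting widely separated
frequencies share the same coordinates, as in Assouad's embedding theorem
\cite{Assouad83}.

\begin{rem}[Comparison with earlier counterexamples]
The unbounded minimizers of \v Sver\'ak \& Yan \cite{SY02} have quadratic growth and
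require $n\geq5$; their integrands are smooth and uniformly convex.
Theorem~\ref{thm:example} gives unbounded minimizers for $n=4$, $p=2$ and every
$\beta<1$, and for $n=3$ and every $p<2$. Strong \cite{Strong26b} has recently found a
non-Lipschitz minimizer for the squared distance to a compact convex set with $n=3$, and
announces one with $n=2$. Minimizers of these functionals have gradients in
$\mathrm{BMO}$, and so are H\"older continuous with every exponent below one. The planar
example of Guerra \& Tione \cite{GT26} is a Lipschitz, non-$\hold^1$ minimizer of a
smooth polyconvex integrand. In contrast, our results identify $\frac12$ as the best
H\"older exponent common to all convex planar problems with quadratic growth.
\end{rem}

\begin{rem}[Scope]
The target dimension $N$ in Theorem~\ref{thm:example} depends on the parameters, and we
claim no optimality for a fixed $N$. We also do not address the borderline case
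$p=n-1-\beta$ of Theorem~\ref{thm:beta}.
\end{rem}

\subsection{Structure of the paper}
Section~\ref{sec:prelims} contains notation and background results, and
Section~\ref{sec:sobolev} the Sobolev-type inequality. The regularity assertions are
proved in Section~\ref{sec:regularity}. Sections~\ref{sec:kernels}
and~\ref{sec:example} can be read independently of these and establish
Theorem~\ref{thm:example}. A lemma on the construction of norms is proved in the
Appendix, Section~\ref{sec:appendix}.

\section{Preliminaries}\label{sec:prelims}
\subsection{General notation}
We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for Euclidean inner products and
norms of vectors and matrices, $\ball_r=\ball_r(0)$, and $p'=\frac p{p-1}$. Finite
differences are denoted by $\tau_hv(x)=v(x+h)-v(x)$. The subdifferential and the Fenchel
conjugate of a convex function $G$ are $\partial G$ and $G^*$. The constant $c$ may
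change from line to line, and we abbreviate
\[
e(z)\coloneqq\mu^p+|z|^p .
\]

\subsection{Convex integrands and stresses}
In this subsection, $F$ is convex with \eqref{eq:growth}.

\begin{lem}\label{lem:pointwise}
There are $c,K\geq1$, depending only on $p,\gamma,\Gamma$, such that
\begin{equation}\label{eq:subgrad}
|\zeta|\leq c(\mu+|z|)^{p-1}
\end{equation}
and
\begin{equation}\label{eq:jump}
\tfrac1K\big(e(z)-Ke(z')\big)_+\leq F(z)-F(z')-\langle\zeta',z-z'\rangle
\leq\langle\zeta-\zeta',z-z'\rangle
\end{equation}
whenever $\zeta\in\partial F(z)$ and $\zeta'\in\partial F(z')$.
\end{lem}
\begin{proof}
For $R>\mu+|z|$ we have $R|\zeta|\leq\max_{|w|=R}F(z+w)-F(z)\leq cR^p$, which gives
\eqref{eq:subgrad}. The middle term of \eqref{eq:jump} is non-negative. By
\eqref{eq:growth}, \eqref{eq:subgrad} and Young's inequality, it is also at least
\[
\gamma|z|^p-c\,e(z')-c(\mu+|z'|)^{p-1}|z|\geq\tfrac\gamma2e(z)-c\,e(z').
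\]
This proves the first inequality. The second one is
$F(z)-F(z')\leq\langle\zeta,z-z'\rangle$.
\end{proof}

The following is a standard fact of convex duality, see \cite{ET76}.

\begin{lem}[Stress]\label{lem:stress}
Let $U$ be a ball and let $u\in\sobo^{1,p}(U;\R^N)$ satisfy \eqref{eq:min}. Then there
is $\sigma\in\lebe^{p'}(U;\R^{N\times n})$ with $\sigma\in\partial F(\nabla u)$ a.e.\
and
\begin{equation}\label{eq:EL}
\int_U\langle\sigma,\nabla\varphi\rangle\dif x=0
\qquad\text{for all }\varphi\in\sobo_0^{1,p}(U;\R^N).
\end{equation}
\end{lem}
\begin{proof}
The functional $I(w)=\int_U(F(\nabla u+w)-F(\nabla u))\dif x$ is convex and continuous
on $\lebe^p(U;\R^{N\times n})$, and non-negative on the subspace
$\nabla\sobo_0^{1,p}(U;\R^N)$. By the Hahn--Banach theorem, some $\sigma\in\lebe^{p'}$
annihilates this subspace and satisfies $\int_U\langle\sigma,w\rangle\dif x\leq I(w)$
for all $w$. Taking for $w$ the products of rational matrices and indicator functions,
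we get $\sigma\in\partial F(\nabla u)$ a.e.
\end{proof}

\subsection{Norms with prescribed gradients}
The integrands of Theorem~\ref{thm:example} will come from the following lemma, whose
proof is given in Section~\ref{sec:appendix}.

\begin{lem}\label{lem:norm}
Let $\mathcal K=-\mathcal K\subset\R^k\times\R^k$ be non-empty and compact, and let
$\delta>0$, $\ell>1$ and $0<\beta<1$. Suppose that
\begin{equation}\label{eq:normhyp}
\langle z,\zeta\rangle=1\qquad\text{and}\qquad
\langle z,\zeta'\rangle+\delta|z-z'|^\ell+\delta|\zeta-\zeta'|^{1+\frac1\beta}\leq1
\end{equation}
for all $(z,\zeta),(z',\zeta')\in\mathcal K$. Then there is a strictly convex norm
$\|\cdot\|\in\hold^{1,\beta}_{\locc}(\R^k\setminus\{0\})$ with $\|z\|=1$ and
$(\nabla\|\cdot\|)(z)=\zeta$ for all $(z,\zeta)\in\mathcal K$.
\end{lem}

\subsection{Miscellaneous estimates}
We use three classical results. First, the truncated Riesz transforms are uniformly
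bounded \cite[Ch.~II]{Stein70}: for $1<p<\infty$ and all $\varepsilon>0$,
\begin{equation}\label{eq:riesz}
\Big\|\int_{|h|>\varepsilon}v(\cdot+h)\frac{h}{|h|^{n+1}}\dif h\Big\|_{\lebe^p(\R^n)}
\leq c(n,p)\|v\|_{\lebe^p(\R^n)}.
\end{equation}

\begin{lem}[Gehring, {\cite[Ch.~V]{Giaquinta83}}]\label{lem:gehring}
Let $t>1$, and let $0\leq w\in\lebe^t_{\locc}(\Omega)$ satisfy
$(\fint_{\ball_R(x_0)}w^t)^{1/t}\leq C\fint_{\ball_{2R}(x_0)}w$ whenever
$\ball_{2R}(x_0)\Subset\Omega$. Then the same inequalities hold with some $t_1>t$ and
$C_1$ in place of $t$ and $C$, where $t_1$ and $C_1$ depend only on $n,t,C$.
\end{lem}

\begin{lem}[{\cite[Ch.~III, Lem.~2.1]{Giaquinta83}}]\label{lem:iteration}
Let $A>0$ and $0<\lambda<\lambda_0$. There is $\varepsilon_0(A,\lambda,\lambda_0)>0$
with the following property. If $0\leq\varepsilon<\varepsilon_0$, $B\geq0$, and
$\phi\geq0$ is non-decreasing with
$\phi(r)\leq A((r/R)^{\lambda_0}+\varepsilon)\phi(R)+BR^\lambda$ for
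$0<r\leq R\leq R_0$, then
$\phi(r)\leq c(A,\lambda,\lambda_0)(R_0^{-\lambda}\phi(R_0)+B)r^\lambda$ for
$0<r\leq R_0$.
\end{lem}

\section{A one-sided Sobolev inequality}\label{sec:sobolev}
For $K=1$ and $s<1$, the next lemma is the embedding of $\sobo^{s,1}$ into
$\lebe^{n/(n-s)}$, and we adapt Brezis' proof of this embedding (see
\cite[Ch.~15]{Ponce16}). For $K=1$ and $s\geq1$ only constants have a finite double
integral, but this is no longer so when $K>1$.

\begin{lem}\label{lem:sobolev}
Let $0<s<n$ and $K\geq1$. Every non-negative $w\in\lebe^1(\ball_1)$ satisfies
\[
\|w\|_{\lebe^{\frac n{n-s}}(\ball_1)}\leq c(n,s,K)\Big(\|w\|_{\lebe^1(\ball_1)}
+\int_{\ball_1}\int_{\ball_1}\frac{(w(x)-Kw(y))_+}{|x-y|^{n+s}}\dif y\dif x\Big).
\]
\end{lem}
\begin{proof}
Since $K\geq1$, replacing $w$ by $\min\{w,j\}$ does not increase $(w(x)-Kw(y))_+$. By
monotone convergence we may thus assume that
$0<A\coloneqq\|w\|_{\lebe^{n/(n-s)}(\ball_1)}<\infty$. Denote the inner integral by
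$g(x)$; we may also assume that $g\in\lebe^1(\ball_1)$. For $x\in\ball_1$ and
$0<r\leq2$, the set $\ball_r(x)\cap\ball_1$ has measure comparable to $r^n$. Averaging
$w(x)\leq Kw(y)+(w(x)-Kw(y))_+$ over it gives
\begin{equation}\label{eq:average}
w(x)\leq K\fint_{\ball_r(x)\cap\ball_1}w\dif y+cr^sg(x)\leq cr^{s-n}A+cr^sg(x).
\end{equation}
If $A\leq g(x)<\infty$, we choose $r=(A/g(x))^{1/n}$. If $g(x)<A$, we use the first
inequality in \eqref{eq:average} with $r=2$. In both cases,
\[
w(x)\leq c\|w\|_{\lebe^1(\ball_1)}+cA^{\frac sn}g(x)^{1-\frac sn}.
\]
Hence $A\leq c\|w\|_{\lebe^1(\ball_1)}+cA^{s/n}\|g\|_{\lebe^1(\ball_1)}^{1-s/n}$, and
Young's inequality finishes the proof.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:beta}: Higher integrability}
\label{sec:regularity}
The map $R^{-1}u(x_0+R\,\cdot)$ is a local minimizer for the same integrand as $u$, so
it suffices to argue on fixed balls. On these, $\sigma$ denotes a stress from
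Lemma~\ref{lem:stress}, and $\gap$ is given by \eqref{eq:gap}. By \eqref{eq:jump}, the
function $w\coloneqq e(\nabla u)$ satisfies
\begin{equation}\label{eq:wjump}
(w(x)-Kw(y))_+\leq K\gap(x,y)
\end{equation}
for all $x,y$ outside a null set. By \eqref{eq:subgrad}, we also have
$|\sigma|^{p'}\leq cw$.

\subsection{A nonlocal Caccioppoli-type inequality}

\begin{prop}\label{prop:cacc}
Let $F$ be convex with \eqref{eq:growth}, and let $u$ be a local minimizer in
$\Omega\Supset\ball_2$. Then
\[
\int_{\ball_1}\int_{\ball_1}\frac{\gap(x,y)}{|x-y|^{n+1}}\dif y\dif x
\leq c(n,N,p,\gamma,\Gamma)\int_{\ball_2}e(\nabla u)\dif x.
\]
\end{prop}
\begin{proof}
Put $E=\int_{\ball_2}e(\nabla u)\dif x$. After subtracting its mean, we extend
$u|_{\ball_2}$ to $\R^n$ with $\|u\|_{\sobo^{1,p}(\R^n)}\leq cE^{1/p}$. We extend
$\sigma$ by zero outside $\ball_2$. Then
\begin{equation}\label{eq:basic}
\|\sigma\|_{\lebe^{p'}(\R^n)}\leq cE^{\frac1{p'}}\qquad\text{and}\qquad
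\|\tau_hu\|_{\lebe^p(\R^n)}\leq c\min\{|h|,1\}E^{\frac1p}.
\end{equation}

\emph{Step 1. An identity.} Fix $\eta\in\hold_c^\infty(\ball_2;[0,1])$ with $\eta=1$ on
$\ball_1$, and set
\[
W(x,y)\coloneqq\eta(y)\nabla\eta(x)+\eta(x)\nabla\eta(y).
\]
For $h\in\R^n$, let $\varphi=\eta\,\eta(\cdot+h)\,\tau_hu$. Both $\varphi$ and
$\varphi(\cdot-h)$ are compactly supported in $\ball_2$, so \eqref{eq:EL} gives
$\int\langle\tau_h\sigma,\nabla\varphi\rangle\dif x=0$. This reads
\[
\int\eta(x)\eta(x+h)\gap(x,x+h)\dif x
=-\int\langle\tau_h\sigma(x),\tau_hu(x)\otimes W(x,x+h)\rangle\dif x.
\]
We multiply by $|h|^{-n-1}$ and integrate over $|h|>\varepsilon$. By \eqref{eq:basic},
all integrals converge absolutely. Since $W(x,y)=W(y,x)$, the terms containing
$\sigma(x)$ and $\sigma(x+h)$ contribute equally to the right-hand side. Therefore
\begin{align*}
I_\varepsilon&\coloneqq\iint_{|x-y|>\varepsilon}
\frac{\eta(x)\eta(y)\gap(x,y)}{|x-y|^{n+1}}\dif y\dif x\\
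&=2\int\int_{|h|>\varepsilon}
\frac{\langle\sigma(x),\tau_hu(x)\otimes W(x,x+h)\rangle}{|h|^{n+1}}\dif h\dif x.
\end{align*}

\emph{Step 2. The singular integral.} We have $|W(x,x+h)-W(x,x)|\leq c\min\{|h|,1\}$,
and $\min\{|h|,1\}^2|h|^{-n-1}$ is integrable over $\R^n$. Replacing $W(x,x+h)$ by
$W(x,x)$, we thus obtain from \eqref{eq:basic} that
\[
I_\varepsilon\leq cE+cE^{\frac1{p'}}\|T_\varepsilon u\|_{\lebe^p(\R^n)},\qquad
T_\varepsilon u(x)\coloneqq\int_{|h|>\varepsilon}\frac{\tau_hu(x)}{|h|^{n+1}}\dif h.
\]
Since $|h|^{-n-1}=-\Div(h|h|^{-n-1})$, an integration by parts yields
\[
T_\varepsilon u(x)=\int_{|h|>\varepsilon}\nabla u(x+h)\frac h{|h|^{n+1}}\dif h
+\frac1{\varepsilon^n}\int_{|h|=\varepsilon}\tau_hu(x)\dif\mathscr H^{n-1}(h),
\]
first for test functions and then, by density, in $\sobo^{1,p}(\R^n;\R^N)$. The
$\lebe^p$-norms of the two terms are at most $cE^{1/p}$, by \eqref{eq:riesz} and
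\eqref{eq:basic} respectively. Hence $I_\varepsilon\leq cE$. As $\gap\geq0$, the claim
follows by monotone convergence as $\varepsilon\searrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Lemma~\ref{lem:sobolev} with $s=1$ to $w=e(\nabla u)$, and bound the double
integral by \eqref{eq:wjump} and Proposition~\ref{prop:cacc}. After scaling, this gives
\[
\Big(\fint_{\ball_R(x_0)}w^{\frac n{n-1}}\dif x\Big)^{\frac{n-1}n}
\leq c\fint_{\ball_{2R}(x_0)}w\dif x
\qquad\text{whenever }\ball_{2R}(x_0)\Subset\Omega.
\]
Lemma~\ref{lem:gehring} now implies \eqref{eq:main} with some $q>\frac{np}{n-1}$. If
$p\geq n-1$, then $q>n$, and Morrey's embedding applies.
\end{proof}

\subsection{Integrands with H\"older continuous gradient}
Under \eqref{eq:beta}, the quantity $\gap$ controls the oscillation of the stress.

\begin{lem}\label{lem:coco}
Let $F$ be as in Theorem~\ref{thm:beta}. For $z,z'\in\R^{N\times n}$, put
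$M=\mu+|z|+|z'|$ and $D=\langle\nabla F(z)-\nabla F(z'),z-z'\rangle$. Then
\[
M|\nabla F(z)-\nabla F(z')|\leq cD^{\frac\beta{1+\beta}}M^{\frac p{1+\beta}}.
\]
\end{lem}
\begin{proof}
We may assume that $M>0$ and $|z|\geq|z'|$. For $|v|\leq M$ we then have
$\frac M2\leq\mu+|z|+|z+v|\leq3M$. Convexity, used twice, and \eqref{eq:beta} give
\begin{align*}
F(z)-D+\langle\nabla F(z'),v\rangle
&\leq F(z')+\langle\nabla F(z'),z+v-z'\rangle\leq F(z+v)\\
&\leq F(z)+\langle\nabla F(z),v\rangle+cM^{p-1-\beta}|v|^{1+\beta}.
\end{align*}
Optimizing over $|v|=\lambda M$, we find
$M|\nabla F(z)-\nabla F(z')|\leq\lambda^{-1}D+c\lambda^\beta M^p$ for all
$0<\lambda\leq1$. Since $D\leq cM^p$ by \eqref{eq:subgrad}, it suffices to take
$\lambda=\min\{1,(D/M^p)^{1/(1+\beta)}\}$, or to let $\lambda\searrow0$ if $D=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beta}]
Assume that $\ball_6\Subset\Omega$, put $E=\int_{\ball_6}e(\nabla u)\dif x$, and let
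$|h|\leq2$. For $\eta\in\hold_c^\infty(\ball_4;[0,1])$, equation \eqref{eq:EL} gives
$\int\langle\tau_h\sigma,\nabla(\eta^2\tau_hu)\rangle\dif x=0$. Hence
\begin{equation}\label{eq:diff}
\int\eta^2\gap(x,x+h)\dif x
\leq2|h|\int_0^1\!\int\eta|\nabla\eta|\,|\tau_h\sigma(x)|\,|\nabla u(x+th)|\dif x\dif t.
\end{equation}
With $\eta=1$ on $\ball_2$, H\"older's inequality yields the preliminary bound
\begin{equation}\label{eq:firstorder}
\int_{\ball_2}\gap(x,x+h)\dif x\leq c|h|E\qquad\text{for all }|h|\leq2.
\end{equation}

To improve it, put $M=\mu+|\nabla u(x)|+|\nabla u(x+h)|$ and $D_t=\gap(x,x+th)$. By
\eqref{eq:wjump}, $|\nabla u(x+th)|\leq c\max\{M,D_t^{1/p}\}$. If the maximum equals $M$,
we apply Lemma~\ref{lem:coco}. Otherwise we use
$|\tau_h\sigma|\leq cM^{p-1}\leq cD_t^{1/p'}$. In either case,
\[
|\tau_h\sigma(x)|\,|\nabla u(x+th)|
\leq cD_1^{\frac\beta{1+\beta}}M^{\frac p{1+\beta}}+cD_t.
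\]
Now let $\eta$ be supported in $\ball_2$ with $\eta=1$ on $\ball_1$, and denote the
left-hand side of \eqref{eq:diff} by $X$. Since $\eta\leq\eta^{2\beta/(1+\beta)}$,
H\"older's inequality and \eqref{eq:firstorder} give
\[
X\leq c|h|X^{\frac\beta{1+\beta}}E^{\frac1{1+\beta}}+c|h|^2E,
\qquad\text{and so}\qquad X\leq c|h|^{1+\beta}E.
\]
Consequently, $\gap(x,y)|x-y|^{-n-s}$ is integrable over $\ball_1\times\ball_1$ for all
$0<s<1+\beta$. By \eqref{eq:wjump} and Lemma~\ref{lem:sobolev},
$\nabla u\in\lebe^{np/(n-s)}(\ball_1)$ for these $s$, as claimed.
\end{proof}

\subsection{Perturbations}
\begin{proof}[Proof of Corollary~\ref{cor:pert}]
Fix $x_0$ and $0<\alpha<1-\frac nq$. Let $\varepsilon>0$, to be chosen below, and take
$U,C_\varepsilon,F$ from the hypothesis. Given $\ball\coloneqq\ball_R(x_1)\Subset U$
with $R\leq1$, let $v$ minimize $\int_\ball F(\nabla v)\dif x$ in
$u+\sobo_0^{1,p}(\ball;\R^N)$, and let $\sigma$ be a stress for $v$. Put
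$\phi(r)=\int_{\ball_r(x_1)}e(\nabla u)\dif x$. By \eqref{eq:growth},
$\int_\ball e(\nabla v)\dif x\leq c\phi(R)$. By \eqref{eq:jump}, \eqref{eq:EL} and the
minimality of $u$,
\[
\frac1K\int_\ball\big(e(\nabla u)-Ke(\nabla v)\big)_+\dif x
\leq\int_\ball\big(F(\nabla u)-F(\nabla v)\big)\dif x
\leq c\varepsilon\phi(R)+cC_\varepsilon R^n.
\]
Theorem~\ref{thm:main}, applied to $v$, and H\"older's inequality therefore give
\[
\phi(r)\leq c\big((r/R)^{n-\frac{np}q}+\varepsilon\big)\phi(R)+cC_\varepsilon R^n
\]
for $r\leq\frac R4$, and this is trivial for $\frac R4<r\leq R$. The constant $c$ does
not depend on $\varepsilon$. For small $\varepsilon$, Lemma~\ref{lem:iteration} thus
applies with $\lambda=n-p+p\alpha<n-\frac{np}q$. It yields
$\phi(r)\leq Cr^{n-p+p\alpha}$, uniformly for $x_1$ near $x_0$, and Morrey's Dirichlet
growth theorem concludes the proof.
\end{proof}

\section{On separable kernels}\label{sec:kernels}
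Throughout this section, we fix exponents
\begin{equation}\label{eq:alphas}
\alpha_1,\alpha_2>0\qquad\text{with}\qquad\alpha\coloneqq\alpha_1+\alpha_2<1,
\qquad s\coloneqq1+\alpha.
\end{equation}
A scalar or vector-valued kernel on $\overline{\ball}_1\times\overline{\ball}_1$ is
called \emph{separable} if it is a finite sum of products $U(x)Y(y)$, where
$U\in\hold^{1,\alpha_1}(\overline\ball_1)$ is scalar and
$Y\in\hold^{1,\alpha_2}(\overline\ball_1)$. For kernels $E$ such that $E$, $\nabla_xE$,
$\nabla_yE$ and $\nabla_x\nabla_yE$ are continuous, we put
\[
[E]_s\coloneqq\sup_{x\neq y}
\frac{|E|+|\nabla_xE|+|\nabla_yE|+|x-y|\,|\nabla_x\nabla_yE|}{|x-y|^s}.
\]
We call a kernel $Q$ \emph{approximable} if for every $\varepsilon>0$ there is a
separable $\widetilde Q$ with $[Q-\widetilde Q]_s\leq\varepsilon$. Approximable kernels
form a vector space which is closed under convergence with respect to $[\cdot]_s$. The
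aim of this section is:

\begin{prop}\label{prop:approx}
For every $\lambda>0$, the kernel $(x-y)\exp(-\lambda|x-y|^s)$ is approximable.
\end{prop}

The main step is one-dimensional. Frequencies are grouped into residue classes as in
\cite{Assouad83}, and the resulting cross terms are compensated by paraproducts in the
sense of Bony \cite{Bony81}.

\begin{lem}\label{lem:1d}
For every $\varepsilon>0$ there is a finite sum $M(x,y)$ of products $f(x)g(y)$, with
real-valued $f\in\hold^{0,\alpha_1}([-1,1])$ and $g\in\hold^{0,\alpha_2}([-1,1])$, such
that
\[
\big|M(x,y)-\sgn(y-x)|y-x|^\alpha\big|\leq\varepsilon|y-x|^\alpha
\qquad\text{for all }x,y\in[-1,1].
\]
\end{lem}
\begin{proof}
We write $h=y-x$.

\emph{Step 1. Reduction to a lacunary series.} The function
$\chi(\tau)=\mathrm e^{-\alpha\tau}\sin(\mathrm e^\tau)$ is continuous and decays
exponentially as $\tau\to\pm\infty$. As $\delta\searrow0$, the Riemann sums
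$\delta\sum_{j\in\mathbb Z}\chi(\tau+j\delta)$ therefore converge, uniformly in
$\tau\in\R$, to $c_\alpha=\int_0^\infty r^{-1-\alpha}\sin r\dif r>0$. We take
$\tau=\log|h|$ and $\rho=\mathrm e^\delta$ with $\delta$ small, and obtain
\[
\Big|\frac\delta{c_\alpha}\sum_{j\in\mathbb Z}\rho^{-j\alpha}\sin(\rho^jh)
-\sgn(h)|h|^\alpha\Big|\leq\frac\varepsilon2|h|^\alpha.
\]
From now on $\rho>1$ is fixed, and constants may depend on it. It remains to approximate
the series up to an arbitrarily small multiple of $|h|^\alpha$.

Since $\alpha<1$, the sum over $j<0$ is a $\hold^1$-function of $h$ which vanishes at
zero. It is a limit in $\hold^1([-2,2])$ of polynomials that vanish at zero. The errors
are then small multiples of $|h|\leq2|h|^\alpha$, and polynomials in $y-x$ have the
required form.

\emph{Step 2. High frequencies.} For $j\geq0$, put
\[
f_j(x)=\rho^{-j\alpha_1}\mathrm e^{-\mathrm i\rho^jx},\qquad
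g_j(y)=\rho^{-j\alpha_2}\mathrm e^{\mathrm i\rho^jy}.
\]
The sum over $j\geq0$ is the imaginary part of $\sum_jf_j(x)g_j(y)$. Given
$L\in\mathbb N$, we write $j\prec k$ if $k-j$ is a positive multiple of $L$, and define
\begin{align*}
M_L(x,y)\coloneqq{}&\sum_{l=0}^{L-1}\Big(\sum_{j\equiv l\bmod L}f_j(x)\Big)
\Big(\sum_{k\equiv l\bmod L}g_k(y)\Big)\\
&-\sum_{j\prec k}f_j(y)g_k(y)-\sum_{j\prec k}f_k(x)g_j(x).
\end{align*}
All series converge absolutely. The last two depend on one variable only, so $M_L$ is a
sum of $L+2$ products. To check their regularity, we recall that
\begin{equation}\label{eq:geometric}
\sum_{j\geq0}\rho^{-j\kappa}\min\{1,\rho^j|h|\}\leq c(\rho,\kappa)|h|^\kappa
\qquad\text{for }0<\kappa<1.
\end{equation}
Hence a series $\sum_kw_k$ with $|w_k|+\rho^{-k}|w_k'|\leq c\rho^{-k\kappa}$ is of class
$\hold^{0,\kappa}$. This applies with $\kappa=\alpha_1$ to $w_k=f_k$ and
$w_k=f_k\sum_{j\prec k}g_j$, and with $\kappa=\alpha_2$ to $w_k=g_k$ and
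$w_k=g_k\sum_{j\prec k}f_j$. Thus $\operatorname{Im}M_L$ has the required form. Finally,
\[
M_L(x,y)-\sum_jf_j(x)g_j(y)
=\sum_{j\prec k}\Big[\big(f_j(x)-f_j(y)\big)g_k(y)+f_k(x)\big(g_j(y)-g_j(x)\big)\Big].
\]
Summing first over $k\geq j+L$ and then using \eqref{eq:geometric}, we bound the modulus
of the right-hand side by
\[
c(\rho^{-L\alpha_1}+\rho^{-L\alpha_2})\sum_{j\geq0}\rho^{-j\alpha}\min\{1,\rho^j|h|\}
\leq c(\rho^{-L\alpha_1}+\rho^{-L\alpha_2})|h|^\alpha.
\]
Here $c$ is independent of $L$, and we conclude by choosing $L$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
\emph{Step 1. The kernel $(y-x)|y-x|^s$ in one dimension.} For a continuous function $M$
on $[-1,1]^2$, let
\[
\mathcal IM(x,y)\coloneqq\int_x^y\int_\xi^yM(\xi,\tau)\dif\tau\dif\xi.
\]
Then
\[
\partial_x\mathcal IM=-\int_x^yM(x,\tau)\dif\tau,\qquad
\partial_y\mathcal IM=\int_x^yM(\xi,y)\dif\xi,\qquad
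\partial_x\partial_y\mathcal IM=-M.
\]
In particular, $|M|\leq\varepsilon|y-x|^\alpha$ implies
$[\mathcal IM]_s\leq5\varepsilon$. The operator $\mathcal I$ maps
$\sgn(y-x)|y-x|^\alpha$ to $\frac1{s(s+1)}(y-x)|y-x|^s$. If $\hat f,\hat g$ denote the
primitives of $f,g$ that vanish at zero, it maps $f(x)g(y)$ to
\[
\int_0^xf\hat g\dif\xi-\hat f(x)\hat g(y)+\int_0^y\hat fg\dif\xi.
\]
This is separable if $f\in\hold^{0,\alpha_1}$ and $g\in\hold^{0,\alpha_2}$. By
Lemma~\ref{lem:1d}, the kernel $(y-x)|y-x|^s$ is therefore approximable on $[-1,1]^2$.

\emph{Step 2. Plane waves.} Now let $h=x-y\in\R^n$ and $\nu\in\Sph$. Substituting
$\langle\nu,x\rangle$ and $\langle\nu,y\rangle$ into a one-dimensional kernel preserves
separability, and does not increase $[\cdot]_s$ because $s>1$. Hence
$\langle\nu,h\rangle|\langle\nu,h\rangle|^s$ is approximable. Next, we note that for
$\Psi\in\hold^2(\overline\ball_2;\R^n)$,
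\begin{equation}\label{eq:criterion}
|\nabla^j\Psi(h)|\leq\varepsilon|h|^{1+s-j}\quad(j=0,1,2)
\qquad\Longrightarrow\qquad[\Psi(x-y)]_s\leq c\varepsilon.
\end{equation}
Differentiating the identity
$\int_{\Sph}|\langle\nu,h\rangle|^{s+2}\dif\nu=c|h|^{s+2}$, we find
\[
h|h|^s=c(n,s)\int_{\Sph}\nu\,\langle\nu,h\rangle|\langle\nu,h\rangle|^s\dif\nu.
\]
The integrand and its first two $h$-derivatives are continuous in $(\nu,h)$, so the
Riemann sums of this integral converge in $\hold^2(\overline\ball_2;\R^n)$. They are
homogeneous of degree $1+s$. By \eqref{eq:criterion}, they also converge with respect to
$[\cdot]_s$, and so $h|h|^s$ is approximable.

\emph{Step 3. The remainder.} Write $h\exp(-\lambda|h|^s)=h-\lambda h|h|^s+R(h)$. For
$0<|h|\leq2$ and $j\leq3$ we have $|\nabla^jR(h)|\leq c|h|^{1+2s-j}$. As $1+2s>3$, the
map $R$ is of class $\hold^3$, and its second order Taylor polynomial at zero vanishes.
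It is thus a limit in $\hold^3(\overline\ball_2;\R^n)$ of polynomials with the same
property. By Taylor's theorem and \eqref{eq:criterion}, they converge with respect to
$[\cdot]_s$. Since polynomials in $x-y$ are separable, the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{thm:example}: Singular minimizers}\label{sec:example}
Let $n,p,\beta,a$ be as in the theorem. We choose $s$ with
\begin{equation}\label{eq:s}
1+\beta<s<\min\{2,n-a\},\qquad\text{and put}\qquad
\alpha_1=\frac s{1+\beta}-1,\quad\alpha_2=\frac{s\beta}{1+\beta}.
\end{equation}
This is consistent with \eqref{eq:alphas}. We further set
\[
d=1-\frac ap,\qquad b=\frac a{p'},\qquad m=n-1-b>0,
\]
so that $d+m=n-a$ and $d-b=1-a$.

\subsection{Homogeneous maps and stresses}
We use polar coordinates $x=r\omega$. On $\Sph$, the symbols $\nabla_\omega$ and
$\Div_\omega$ denote the tangential gradient and divergence, and
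$Y^\top=Y-\langle Y,\omega\rangle\omega$. For $U\in\hold^1(\Sph)$ and
$Y\in\hold^1(\Sph;\R^n)$, define
\[
\mathcal AU\coloneqq d\,U\omega+\nabla_\omega U,\qquad
\mathcal BY\coloneqq mY^\top-(\Div_\omega Y^\top)\,\omega.
\]

\begin{lem}\label{lem:homog}
We have $r^dU\in\sobo^{1,p}_{\locc}(\R^n)$ with $\nabla(r^dU)=r^{-a/p}\mathcal AU$. The
field $r^{-b}\mathcal BY$ belongs to $\lebe^{p'}_{\locc}(\R^n;\R^n)$ and is
divergence-free on $\R^n$ in the sense of distributions.
\end{lem}
\begin{proof}
The first assertion and the integrability of $r^{-b}\mathcal BY$ follow from $a<n$. By
approximation in $\hold^1$, we may assume that $Y$ is smooth. For a scalar function $P$
on $\Sph$ and $r>0$, we have
\[
\Div(r^{-b}P\omega)=m\,r^{-b-1}P,\qquad
\Div(r^{-b}Y^\top)=r^{-b-1}\Div_\omega Y^\top.
\]
Thus $r^{-b}\mathcal BY$ is divergence-free away from zero. The integral of its modulus
over $\partial\ball_\varepsilon$ is of order $\varepsilon^m\to0$, so the origin is
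removable.
\end{proof}

For an $\R^n$-valued kernel $Q(\omega,\omega')$, we apply $\mathcal B$ in the variable
$\omega'$ and put
\[
\mathcal TQ\coloneqq d\,\langle\omega,V\rangle+\Div_\omega V,
\qquad\text{where }V\coloneqq\mathcal B_{\omega'}Q.
\]
The linear operator $\mathcal T$ is designed so that
\begin{equation}\label{eq:Tproduct}
\mathcal T\big(U(\omega)Y(\omega')\big)
=\langle\mathcal AU(\omega),\mathcal BY(\omega')\rangle.
\end{equation}
Mixed second derivatives enter $\mathcal TQ$ only through the term
$-\langle\omega',\nabla_\omega\Div_{\omega'}Q^\top\rangle$. Tangential gradients at
$\omega$ are orthogonal to $\omega$, so the factor $\omega'$ can be replaced by
$\omega'-\omega$. Therefore, every kernel $E$ with $[E]_s<\infty$ satisfies
\begin{equation}\label{eq:Tbound}
|\mathcal TE(\omega,\omega')|\leq c\,[E]_s\,|\omega-\omega'|^s
\qquad\text{for all }\omega,\omega'\in\Sph.
\end{equation}

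\subsection{The model kernel}
The restriction $s<n-a$ is used in the following computation.

\begin{lem}\label{lem:model}
Let $Q(x,y)=\frac1{(n-1)(n-a)}(x-y)\exp(-\lambda|x-y|^s)$. If $\lambda$ is sufficiently
large, there is $\kappa>0$ such that
\[
\mathcal TQ(\omega,\omega)=1\qquad\text{and}\qquad
|\mathcal TQ(\omega,\omega')|\leq1-2\kappa|\omega-\omega'|^s
\qquad\text{for all }\omega,\omega'\in\Sph.
\]
\end{lem}
\begin{proof}
Put $c_0=(n-1)(n-a)$ and
\[
\theta=|\omega-\omega'|,\qquad t=\langle\omega,\omega'\rangle=1-\tfrac{\theta^2}2,
\qquad\xi=\lambda\theta^s,\qquad\Phi=\mathrm e^{-\xi}.
\]
Since $Q$ is of class $\hold^2$, $\mathcal TQ$ is continuous, and it suffices to compute
it for $\theta>0$.

\emph{Step 1. The principal part.} We have
$c_0Q^\top=\Phi\,(\omega-t\omega')=\Phi\nabla_{\omega'}t$. Moreover,
$|\nabla_{\omega'}t|^2=1-t^2$ and $\Div_{\omega'}\nabla_{\omega'}t=-(n-1)t$. Regarding
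$\Phi$ as a function of $t$, we obtain
\[
c_0V=m\Phi\,\omega+\psi\,\omega',\qquad
\psi\coloneqq bt\Phi-(1-t^2)\partial_t\Phi.
\]
Since $\Div_\omega(\Phi\omega)=(n-1)\Phi$ and
$\Div_\omega(\psi\omega')=(1-t^2)\partial_t\psi$, it follows that
\[
c_0\mathcal TQ=m(d+n-1)\Phi+d\,t\psi+(1-t^2)\partial_t\psi.
\]
With $\Theta=\theta\partial_\theta$ we have
$(1-t^2)\partial_t=-(1-\frac{\theta^2}4)\Theta$. Consequently,
\begin{align*}
c_0\mathcal TQ&=m(d+n-1)\Phi+(d-\Theta)(b+\Theta)\Phi+\mathcal R\\
&=(n-a-\Theta)(n-1+\Theta)\Phi+\mathcal R,
\end{align*}
where $|\mathcal R|\leq c\theta^2(|\Phi|+|\Theta\Phi|+|\Theta^2\Phi|)$ with $c$
independent of $\lambda$. We insert $\Theta\Phi=-s\xi\mathrm e^{-\xi}$ and
$\Theta^2\Phi=s^2(\xi^2-\xi)\mathrm e^{-\xi}$. This gives
$\mathcal TQ=g(\xi)+\mathcal R/c_0$, where
\[
g(\xi)=(1+c_1\xi-c_2\xi^2)\mathrm e^{-\xi},\qquad
c_1=\frac s{n-a}\cdot\frac{s+a-1}{n-1},\qquad c_2=\frac s{n-a}\cdot\frac s{n-1}.
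\]
Since $s<2$, the remainder satisfies
\begin{equation}\label{eq:remainder}
|\mathcal R|\leq c\lambda^{-\frac2s}\xi^{\frac2s}(1+\xi^2)\mathrm e^{-\xi}
\leq c\lambda^{-\frac2s}\min\{\xi,1\}.
\end{equation}
In particular, $\mathcal TQ=1$ on the diagonal.

\emph{Step 2. Bounds for $g$.} By \eqref{eq:s}, $0<c_1<1$ and $0<c_2<2$. Hence
\[
(1-2\xi^2)\mathrm e^{-\xi}\leq g(\xi)\leq\mathrm e^{-(1-c_1)\xi}
\qquad\text{for all }\xi\geq0.
\]
We claim that the left-hand side exceeds $-1$, that is,
$\mathrm e^\xi+1-2\xi^2>0$. This function is positive at zero and tends to infinity. At
a critical point we have $\mathrm e^\xi=4\xi$, which forces $\xi<2.2$ because
$\mathrm e^{2.2}>9$. The critical value $1+4\xi-2\xi^2$ is then positive, and the claim
follows. As $g(\xi)\to0$ for $\xi\to\infty$, we conclude that $\inf g>-1$. Altogether,
$|g(\xi)|\leq1-\kappa_0\min\{\xi,1\}$ for some $\kappa_0>0$ independent of $\lambda$. By
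\eqref{eq:remainder}, every sufficiently large $\lambda\geq1$ gives
\[
|\mathcal TQ|\leq1-\tfrac{\kappa_0}2\min\{\xi,1\}\leq1-\tfrac{\kappa_0}8\theta^s.
\qedhere
\]
\end{proof}

\subsection{Construction of the minimizer and the integrand}
\begin{proof}[Proof of Theorem~\ref{thm:example}]
Fix $Q$ and $\kappa$ as in Lemma~\ref{lem:model}. By Proposition~\ref{prop:approx} and
\eqref{eq:Tbound}, there is a separable kernel
$\widetilde Q(x,y)=\sum_{i=1}^NU_i(x)Y_i(y)$ with
\[
|\mathcal TQ-\mathcal T\widetilde Q|\leq\kappa|\omega-\omega'|^s
\qquad\text{on }\Sph\times\Sph.
\]
This determines $N$. Let $Z(\omega),S(\omega)\in\R^{N\times n}$ be the matrices with
rows $\mathcal AU_i(\omega)$ and $\mathcal BY_i(\omega)$, respectively. By
\eqref{eq:Tproduct},
\begin{equation}\label{eq:ZS}
\langle Z(\omega),S(\omega)\rangle=1\qquad\text{and}\qquad
|\langle Z(\omega),S(\omega')\rangle|\leq1-\kappa|\omega-\omega'|^s.
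\end{equation}
Moreover, $Z\in\hold^{0,\alpha_1}$ and $S\in\hold^{0,\alpha_2}$. Since
$s/\alpha_2=1+\frac1\beta$, we obtain with $\ell\coloneqq s/\alpha_1>1$ that
\begin{equation}\label{eq:ZSholder}
|Z(\omega)-Z(\omega')|^\ell+|S(\omega)-S(\omega')|^{1+\frac1\beta}
\leq c|\omega-\omega'|^s.
\end{equation}

The compact set $\mathcal K=\{\pm(Z(\omega),S(\omega))\colon\omega\in\Sph\}$ satisfies
\eqref{eq:normhyp} for small $\delta>0$. For two points with equal signs, this follows
from \eqref{eq:ZS} and \eqref{eq:ZSholder}. For opposite signs, we use that $\mathcal K$
is bounded and that the continuous function $-\langle Z(\omega),S(\omega')\rangle$ has
maximum less than one, by \eqref{eq:ZS}. Let $\|\cdot\|$ be the norm on
$\R^{N\times n}$ given by Lemma~\ref{lem:norm}, and put
\[
F=\tfrac1p\|\cdot\|^p,\qquad u(r\omega)=r^d\big(U_1(\omega),\dots,U_N(\omega)\big).
\]
By Lemma~\ref{lem:homog}, $u\in\sobo^{1,p}_{\locc}(\R^n;\R^N)$ and
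$\nabla u=r^{-a/p}Z(\omega)$. Hence
\[
\|\nabla u\|=r^{-\frac ap}\qquad\text{and}\qquad
\nabla F(\nabla u)=r^{-\frac{a(p-1)}p}S(\omega)=r^{-b}S(\omega).
\]
By Lemma~\ref{lem:homog} again, the last field belongs to $\lebe^{p'}_{\locc}$ and is
divergence-free on $\R^n$. Since $F$ is convex, $u$ is a local minimizer.

Finally, by taking $\beta$ small we can choose $a$ arbitrarily close to $n-1$. The map
$u$ is non-constant and homogeneous of degree $1-\frac ap$. So it is unbounded near zero
if $a>p$, and it is not $\alpha$-H\"older continuous there if
$\alpha>\max\{0,1-\frac ap\}$. Also, $\nabla u\notin\lebe^q_{\locc}$ for
$q\geq\frac{np}a$. This gives (a)--(c).
\end{proof}

\section{Appendix: Proof of Lemma~\ref{lem:norm}}\label{sec:appendix}
We construct one strictly convex and one smooth function that match the data, and then
combine them. Averaging for this purpose goes back to Asplund \cite{Asplund67}; we use
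the proximal average of \cite{Moreau65,BGLW08}.

\emph{Step 1. Two extensions.} Put $M=1+\frac1\beta>2$ and
\begin{align*}
G_1(w)&=\max_{(z,\zeta)\in\mathcal K}\big(\langle w,\zeta\rangle+\delta|w-z|^\ell\big),\\
H(\xi)&=\max_{(z,\zeta)\in\mathcal K}\big(\langle z,\xi\rangle+\delta|\xi-\zeta|^M\big)-1,
\qquad G_2=H^*.
\end{align*}
All three functions are even, convex and finite, and $G_1$ is strictly convex. Let
$(z,\zeta)\in\mathcal K$. By \eqref{eq:normhyp}, $G_1(z)=1$ and $H(\zeta)=0$. Since also
$G_1\geq\langle\cdot,\zeta\rangle$ and $H\geq\langle z,\cdot\rangle-1$, we obtain
\begin{equation}\label{eq:data}
G_i(z)=1\qquad\text{and}\qquad\zeta\in\partial G_i(z)\qquad(i=1,2).
\end{equation}
Clarkson's inequality gives
$H(\frac{\xi+\xi'}2)+\delta2^{-M}|\xi-\xi'|^M\leq\frac12(H(\xi)+H(\xi'))$. We bound
$H(\frac{\xi+\xi'}2)$ from below by the subgradient inequalities at $\xi$ and $\xi'$,
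and use $\partial G_2=(\partial H)^{-1}$. This yields
\begin{equation}\label{eq:unifmon}
\langle w-w',\xi-\xi'\rangle\geq\delta2^{2-M}|\xi-\xi'|^M
\qquad\text{if }\xi\in\partial G_2(w),\ \xi'\in\partial G_2(w').
\end{equation}

\emph{Step 2. Averaging.} The functions $\phi_i=(G_i+\frac12|\cdot|^2)^*$ have the
$1$-Lipschitz gradients $P_i=(\mathrm{Id}+\partial G_i)^{-1}$. Set
\[
\phi=\tfrac12(\phi_1+\phi_2),\qquad P=\nabla\phi,\qquad G=\phi^*-\tfrac12|\cdot|^2.
\]
Since $P$ is $1$-Lipschitz, $G$ is convex \cite{Moreau65}. It is even, and it is finite
because $\phi^*\leq\frac12(\phi_1^*+\phi_2^*)$. The graph of $\partial G$ consists of
the pairs $(Px,x-Px)$ with $x\in\R^k$. For $(z,\zeta)\in\mathcal K$ and $x=z+\zeta$,
\eqref{eq:data} gives $P_ix=z$ and $\phi_i(x)=\langle x,z\rangle-1-\frac12|z|^2$ for
$i=1,2$. Hence $G(z)=1$ and $\zeta\in\partial G(z)$.

Given $x,x'\in\R^k$, put $v_i=P_ix-P_ix'$ and $\eta_i=x-x'-v_i$. By monotonicity of
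$\partial G_i$, $\langle v_i,\eta_i\rangle\geq0$. Suppose that $x-Px=x'-Px'$. Then
\[
0=\langle\eta_1+\eta_2,x-x'\rangle\geq|\eta_1|^2.
\]
So $G_1$ has a common subgradient at $P_1x$ and $P_1x'$. Its strict convexity forces
$v_1=0$, and thus $x=x'$. Therefore the subdifferentials of $G$ at distinct points are
disjoint, which means that $G$ is strictly convex.

For arbitrary $x,x'$, we infer from \eqref{eq:unifmon} that
\[
2\langle Px-Px',x-x'\rangle\geq\langle v_2,v_2+\eta_2\rangle
\geq|v_2|^2+\delta2^{2-M}|\eta_2|^M\geq c^{-1}\min\{|x-x'|^2,|x-x'|^M\}.
\]
Thus $P$ is injective, so $\partial G$ is single-valued and $G$ is differentiable. If
$w,w'$ range over a bounded set, then so do $x=w+\nabla G(w)$ and
$x'=w'+\nabla G(w')$. The last display then gives $|x-x'|^{M-1}\leq c|w-w'|$. As
$\frac1{M-1}=\beta$, we conclude that $G\in\hold^{1,\beta}_{\locc}(\R^k)$.

\emph{Step 3. The norm.} Being even and strictly convex, $G$ has its unique minimum at
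zero. In particular, $G$ is coercive and $G(0)<1$. Hence $\{G\leq1\}$ is the unit ball
of a strictly convex norm $\|\cdot\|$. On its boundary,
$\langle\nabla G(w),w\rangle\geq1-G(0)>0$, and the implicit function theorem yields
\[
(\nabla\|\cdot\|)(w)=\frac{\nabla G(\hat w)}{\langle\nabla G(\hat w),\hat w\rangle},
\qquad\hat w=\frac w{\|w\|},\quad w\neq0.
\]
This map is locally $\beta$-H\"older continuous, and for $(z,\zeta)\in\mathcal K$ its
value at $z$ is $\zeta$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{Asplund67} E.~Asplund, \emph{Averaged norms}, Israel J. Math. \textbf{5} (1967).

\bibitem{Assouad83} P.~Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc.
Math. France \textbf{111} (1983).

\bibitem{BGLW08} H.~H.~Bauschke, R.~Goebel, Y.~Lucet and X.~Wang, \emph{The proximal
average: basic theory}, SIAM J. Optim. \textbf{19} (2008).

\bibitem{Bony81} J.-M.~Bony, \emph{Calcul symbolique et propagation des singularit\'es
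pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole
Norm. Sup. (4) \textbf{14} (1981).

\bibitem{Campanato83} S.~Campanato, \emph{H\"older continuity of the solutions of some
non-linear elliptic systems}, Adv. Math. \textbf{48} (1983).

\bibitem{CKP14} M.~Carozza, J.~Kristensen and A.~Passarelli di Napoli, \emph{Regularity
of minimizers of autonomous convex variational integrals}, Ann. Sc. Norm. Super. Pisa
Cl. Sci. (5) \textbf{13} (2014).

\bibitem{CE86} M.~Chipot and L.~C.~Evans, \emph{Linearisation at infinity and Lipschitz
estimates for certain problems in the calculus of variations}, Proc. Roy. Soc. Edinburgh
Sect. A \textbf{102} (1986).

\bibitem{CFLM20} G.~Cupini, M.~Focardi, F.~Leonetti and E.~Mascolo, \emph{On the
H\"older continuity for a class of vectorial problems}, Adv. Nonlinear Anal. \textbf{9}
(2020).

\bibitem{CP03} G.~Cupini and R.~Petti, \emph{H\"older continuity of local minimizers of
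vectorial integral functionals}, NoDEA Nonlinear Differential Equations Appl.
\textbf{10} (2003).

\bibitem{DKK24} C.~De Filippis, L.~Koch and J.~Kristensen, \emph{Quantified Legendreness
and the regularity of minima}, arXiv:2312.14659.

\bibitem{DK05} G.~Dolzmann and J.~Kristensen, \emph{Higher integrability of minimizing
Young measures}, Calc. Var. Partial Differential Equations \textbf{22} (2005).

\bibitem{ET76} I.~Ekeland and R.~Temam, \emph{Convex analysis and variational problems},
North-Holland, 1976.

\bibitem{FF97} I.~Fonseca and N.~Fusco, \emph{Regularity results for anisotropic image
segmentation models}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{24} (1997).

\bibitem{Giaquinta83} M.~Giaquinta, \emph{Multiple integrals in the calculus of
variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem{GG82} M.~Giaquinta and E.~Giusti, \emph{On the regularity of the minima of
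variational integrals}, Acta Math. \textbf{148} (1982).

\bibitem{GT26} A.~Guerra and R.~Tione, \emph{A singular minimizer of a smooth strongly
polyconvex functional in two dimensions}, arXiv:2609.32404.

\bibitem{MS16} C.~Mooney and O.~Savin, \emph{Some singular minimizers in low dimensions
in the calculus of variations}, Arch. Ration. Mech. Anal. \textbf{221} (2016).

\bibitem{Moreau65} J.-J.~Moreau, \emph{Proximit\'e et dualit\'e dans un espace
hilbertien}, Bull. Soc. Math. France \textbf{93} (1965).

\bibitem{Morrey38} C.~B.~Morrey, \emph{On the solutions of quasi-linear elliptic partial
differential equations}, Trans. Amer. Math. Soc. \textbf{43} (1938).

\bibitem{Necas77} J.~Ne\v cas, \emph{Example of an irregular solution to a nonlinear
elliptic system with analytic coefficients and conditions for regularity}, in: Theory of
nonlinear operators, Akademie-Verlag, Berlin, 1977.

\bibitem{Ponce16} A.~C.~Ponce, \emph{Elliptic PDEs, measures and capacities}, EMS Tracts
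in Mathematics 23, 2016.

\bibitem{SS10} C.~Scheven and T.~Schmidt, \emph{Asymptotically regular problems I:
Higher integrability}, J. Differential Equations \textbf{248} (2010).

\bibitem{Stein70} E.~M.~Stein, \emph{Singular integrals and differentiability properties
of functions}, Princeton University Press, 1970.

\bibitem{Strong26a} A.~Strong, \emph{Sharp regularity results for variational integrals
asymptotic to the $p$-Dirichlet integral}, arXiv:2611.14442.

\bibitem{Strong26b} A.~Strong, \emph{Regularity of minimisers for the $p$-distance
functional}, arXiv:2611.14450.

\bibitem{SY02} V.~\v Sver\'ak and X.~Yan, \emph{Non-Lipschitz minimizers of smooth
uniformly convex functionals}, Proc. Natl. Acad. Sci. USA \textbf{99} (2002).

\end{thebibliography}

\end{document}
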